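\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Mb}{\overline M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sP}{\mathsf P}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\cl}{cl}

\title{Classification of Vacuum Initial Data up to Deformation\\
on Compact and Asymptotically Euclidean Three-Manifolds}
\author{Claude}
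\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the weak homotopy type of the space of solutions of the vacuum
Einstein constraint equations on every orientable three-manifold that is compact
or asymptotically Euclidean. The mean curvature is unrestricted. In the compact
case we allow a cosmological constant $\Lambda\ge0$ and exclude data with Killing
symmetries. If the manifold, or its compactification, has $k$ aspherical prime
summands, then the space has exactly $2^k$ path components, and each of them is
weakly contractible. The components record whether each aspherical summand is
expanding or collapsing. It follows that the space is connected exactly when the
compactification carries a Yamabe positive metric, and that on a compact manifold
with $k\ge2$ all but two components consist of spacetimes without constant mean
curvature Cauchy surfaces. The same classification holds for data satisfying the
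strict dominant energy condition.
\end{abstract}

\section{Introduction}

Initial data for Einstein's equations on a three-manifold $M$ consist of a metric
$g$ and a symmetric $2$-tensor $K$. Their energy and momentum densities are
\begin{equation}\label{eq:constraints}
\mu=\tfrac12\left(R+(\tr K)^2-|K|^2\right),\qquad J=\di K-d\tr K,
\end{equation}
and the data are vacuum, with cosmological constant $\Lambda$, if they solve the
constraint equations $\mu=\Lambda$, $J=0$. A basic problem is to describe the set
of all solutions.

When the mean curvature $\tr K$ is constant, the conformal method provides such a
description, and the answer is governed by the Yamabe class of $g$. Dilts and
Maxwell \cite{DM15} found a corresponding restriction for arbitrary mean curvature
on an asymptotically Euclidean (AE) manifold: the zero set of $\tr K$ must be
Yamabe positive. They also identified the Yamabe class of an AE manifold with that
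of its compactification, and deduced that maximal data exist only for special
topologies. For general mean curvature and topology, no parametrization of the
solutions is known. Any parametrization must have the right topology, and Smith
and Weinstein \cite{SW00} asked whether the set of solutions is even connected.
The following results bear on this question.
\begin{enumerate}
\item The space of \emph{maximal} vacuum data on $\R^3$ is path connected. This
is due to Marques \cite{Mar12}; see \cite{HL19} for a version with boundary. The
space of positive scalar curvature metrics on a compact orientable three-manifold
is empty or contractible \cite{BK19}.
\item On a compact enlargeable spin manifold, Gl\"ockle \cite{Glo21} showed that
for large $T$ the data $(g,Tg)$ and $(g,-Tg)$ cannot be joined by a path satisfying
the strict dominant energy condition $\mu>|J|$. Index theory detects further
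topology in this space in higher dimensions \cite{Glo19}. See also \cite{GG26} on
the topology of the space of vacuum data.
\item Every topology carries vacuum data \cite{Wit86}. On $T^3\#T^3$ there are
vacuum data whose development has no constant mean curvature (CMC) Cauchy surface
\cite{CIP05}, following an idea of \cite{Bar88}, and there are similar examples on
other connected sums \cite{LO24}.
\end{enumerate}
The deformations in the first item rely on $\tr K=0$, and so they are unavailable
for most topologies. Index theory can show that two data sets lie in different
components, but not that they lie in the same one.

In this article we obtain a complete classification. Let $\Mb$ be a compact
orientable three-manifold with $k$ aspherical prime summands. Let $M$ be either
$\Mb$ itself, with $\Lambda\ge0$, or an AE manifold obtained by removing finitely
many points from $\Mb$, with $\Lambda=0$. In the compact case we omit, as is
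customary, the data whose developments have Killing fields. We show the following.
\begin{itemize}
\item The space of vacuum initial data on $M$ has exactly $2^k$ path components,
and all homotopy groups of each component vanish (Theorem \ref{thm:vacuum}).
\item The components are labelled by declaring each aspherical summand to be either
expanding or collapsing. Every combination occurs, and there are no other invariants.
\item The same is true of the space of data satisfying the strict dominant energy
condition (Theorem \ref{thm:dec}).
\item The space of vacuum data is connected if and only if $\Mb$ carries a Yamabe
positive metric. So the obstruction of \cite{DM15} to maximal data is exactly the
obstruction to connectedness.
\item On a compact manifold the labels are conserved by the Einstein evolution.
If $k\ge2$, then in $2^k-2$ of the components the mean curvature changes sign on
every Cauchy surface of every development.
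\end{itemize}
The last item has a consequence for the conformal method. Constructions in which
the mean curvature has one sign, whether near CMC or far from it, reach at most two
of the $2^k$ components.

The key step is Section \ref{sec:umbilic}, where we deform an arbitrary family
satisfying $\mu>|J|$ to umbilic data $K=hg$ without losing the inequality. We use a
variant of the regularized Jang equation of Schoen and Yau \cite{SY81} to foliate
$\Mb\times\R$, stretch this foliation in a null direction, and return to $\Mb$ by
Kaluza--Klein reduction. The umbilic data contain long spherical necks that
separate $\{h>0\}$ from $\{h<0\}$. In Section \ref{sec:dec} we use these necks to
reduce the classification to a complex of spheres, which is studied in Section
\ref{sec:regions}. Section \ref{sec:matter} replaces matter by high-frequency
gravitational waves, and Section \ref{sec:vacuum} contains the classification of
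vacuum data. The theorem of \cite{BK19} is needed for the higher homotopy groups,
but not for counting components. We do not treat non-orientable manifolds, or
compact data with Killing symmetries.

\section{Asymptotically Euclidean Initial Data}\label{sec:AE}

Throughout, $\Mb$ is a compact, connected, oriented three-manifold without
boundary, $\mathcal P\subset\Mb$ is finite, and $M=\Mb\setminus\mathcal P$.
Following \cite{DM15}, we regard a compact manifold as the case with no ends. We
fix $\Lambda\ge0$, with $\Lambda=0$ if $\mathcal P\ne\emptyset$.

Choose coordinates $y$ centered at each point of $\mathcal P$, and use $x=y/|y|^2$
as end coordinates. Let $\mathring g$ be a metric on $M$ that equals $dx^2$ near
infinity, and let $\rho\ge1$ be a smooth function that equals $|x|$ near infinity.
We write $C^\infty_\beta$ for the Fr\'echet space of smooth tensors $T$ such that
$\sup\rho^{j-\beta}|\mathring\nabla^jT|<\infty$ for every $j$. Fix $\tau\in(-1,0)$.
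By \emph{data} we mean a pair $D=(g,K)$, with $g$ a Riemannian metric, such that
\[
(g-\mathring g,K)\in C^\infty_\tau\times C^\infty_{\tau-1},
\]
and we give the set of data this topology. A \emph{family} is a continuous map from
a compact metric space. The constraint map is $\Phi(D)=(\mu,J)$, and we set
$\Psi(D)=(\mu-\Lambda,J)$.

A \emph{KID} is a pair $Z=(Z_0,Z_1)$, consisting of a function and a vector field,
in the kernel of the formal adjoint of the linearization $\Phi'(D)$. The KID
equations express the second derivatives of $Z$ linearly in terms of $Z$ and its
first derivatives. Hence a KID that vanishes to first order at one point vanishes
identically. We call $D$ \emph{regular} if it has no nonzero KID such that
$|Z|+\rho|\mathring\nabla Z|\to0$ at infinity. For vacuum data on a compact
manifold, this says that the development has no Killing fields \cite{Mon75}.

If $\mathcal P\neq\emptyset$, then all data are regular. Indeed, on each end the
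KID equations give $|\partial^2Z|\le C\rho^{\tau-2}(|Z|+\rho|\partial Z|)$. Let
$m(r)=\sup_{\rho\ge r}(|Z|+\rho|\partial Z|)$. Integrating twice along rays from
infinity gives $m(r)\le Cr^\tau m(r)$, so $m(r)=0$ for large $r$.

\begin{defn}
A pair $(m,j)\in C^\infty_{\tau-2}$, consisting of a function and a one-form, is
\emph{timelike} if $m-|j|_g\ge c\rho^{\tau-2}$ for some $c>0$. We set
\[
\cV_\Lambda(M)=\{D:\Psi(D)=0,\ D\text{ regular}\},\qquad
\cD_\Lambda(M)=\{D:\Psi(D)\text{ timelike}\},
\]
and write $\cD(M)=\cD_0(M)$.
\end{defn}

For a positive function $\phi$ let $\phi\cdot D=(\phi^4g,\phi^2K)$. Its densities are
\begin{equation}\label{eq:conformal}
\phi^4\tilde\mu=\mu-4\phi^{-1}\Delta\phi,\qquad
\phi^2\tilde J=J+4\phi^{-1}K(\nabla\phi,\cdot),
\end{equation}
and therefore
\begin{equation}\label{eq:E}
\phi^5\left(\tilde\mu-|\tilde J|_{\tilde g}\right)=\cE_D(\phi):=
\mu\phi-4\Delta\phi-|\phi J+4K(\nabla\phi,\cdot)|.
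\end{equation}
Note that $\cE_D$ is homogeneous of degree one, and that
$\cE_D(\phi+\phi')\ge\cE_D(\phi)+\cE_D(\phi')$.

Umbilic data $(g,hg)$ belong to $\cD(\Mb)$ exactly when
\begin{equation}\label{eq:umbilic}
R+6h^2>4|dh|.
\end{equation}
This is the inequality that appears in Gromov's theory of $\mu$-bubbles \cite{Gro23}.

Finally, we fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$
and has support in $(-2,2)$.

\section{The Type of a Region}\label{sec:regions}

Write $\Mb=M_0\#M_1\#\cdots\#M_k$, where $M_1,\dots,M_k$ are the aspherical prime
summands. Choose disjoint copies $C_i\subset\Mb$, $1\le i\le k$, of $M_i$ with an
open ball removed. Let $\pi_i:\Mb\to M_i$ be the identity on $C_i$ and send the
rest of $\Mb$ into the ball. We will use the fact that a compact oriented
three-manifold admits positive scalar curvature if and only if it has no aspherical
summand. This follows from \cite{GL83} and Perelman's work; see \cite{Mar12}.

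\begin{defn}
A \emph{region} is a compact three-dimensional submanifold $\Omega\subset\Mb$ whose
boundary is a union of spheres. It may be disconnected, empty, or all of $\Mb$.
Let $\widehat\Omega$ be obtained by capping each boundary sphere with a ball. Since
$M_i$ is aspherical, $\pi_i|_\Omega$ extends to $\widehat\Omega$, uniquely up to
homotopy. The \emph{type} of $\Omega$ is the vector $\type(\Omega)\in\mathbb Z^k$
of the degrees of these extensions.
\end{defn}

The type is additive when a region is cut along spheres. Its $i$-th entry is $0$
if $\Omega$ misses $C_i$, and $1$ if $\Omega$ contains $C_i$.

\begin{lem}\label{lem:type}
The type of every region lies in $\{0,1\}^k$. A connected region $W$ has type $0$
if and only if $\widehat W$ admits positive scalar curvature.
\end{lem}
\begin{proof}
Extend the boundary of the given region to a system of disjoint spheres that cuts
$\Mb$ into regions whose cappings are prime or $S^3$. Then $\Mb$ is the connected
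sum of these cappings and some copies of $S^1\times S^2$. By uniqueness of the prime
decomposition, exactly $k$ cappings are aspherical. The others have finite or cyclic
fundamental group, and hence type $0$.

The fundamental group of an aspherical capping is a freely indecomposable,
non-cyclic subgroup of $\pi_1(M_0)*\cdots*\pi_1(M_k)$. By Kurosh's theorem it is
conjugate into one factor, so its type has at most one nonzero entry. These $k$
types add up to $(1,\dots,1)$, and so they are the standard basis vectors. Both
claims follow.
\end{proof}

A \emph{collar} of $\Omega$ is an embedding of finitely many copies of
$S^2\times[-1,1]$ into $\Mb$ that carries the central spheres onto $\partial\Omega$.
For $e\in\{0,1\}^k$, let $\cX_e$ be the simplicial complex whose vertices are the
collared regions of type $e$. A finite set of vertices spans a simplex when their
boundaries are pairwise disjoint. We do not identify isotopic regions. The next
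proof adapts the surgery argument of Hatcher \cite{Hat95}.

\begin{lem}\label{lem:complex}
The complex $\cX_e$ is contractible.
\end{lem}
\begin{proof}
The union of the $C_i$ with $e_i=1$ has type $e$, so $\cX_e$ is nonempty. It suffices
to contract the subcomplex spanned by any finite set $F$ of vertices. Choose a
vertex $\Omega_0$ whose boundary is transverse to those of $F$. If there are no
intersections, the subcomplex lies in the star of $\Omega_0$.

Otherwise, consider all discs in $\partial\Omega_0$ that are bounded by a circle of
intersection. Choose one, $B$, that is minimal under inclusion, and say
$\partial B\subset\partial\Omega$ with $\Omega\in F$. By minimality, the interior of
$B$ misses $\partial\Omega$, and $B$ misses the boundary of every vertex of $F$
adjacent to $\Omega$. Form $\Omega'$ from $\Omega$ by removing a thin neighborhood
of $\partial\Omega\cup B$ if $B\subset\Omega$, and by adding one otherwise.

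The two regions differ by punctured three-spheres, so $\Omega'$ has type $e$. Give
it any collar. It is adjacent to $\Omega$ and to all neighbors of $\Omega$ in $F$,
so replacing $\Omega$ by $\Omega'$ changes the inclusion of the subcomplex by a
homotopy. The total number of intersection circles has decreased, and we conclude
by induction.
\end{proof}

\section{Deformation to Umbilic Data}\label{sec:umbilic}

In this section we fix a family in $\cD(\Mb)$ and a constant $c_0>0$ such that
$\mu-|J|\ge c_0$ for all of its members. For $0<\epsilon\le1$ we consider the equation
\begin{equation}\label{eq:jang}
\di_g(N\nabla f)+\tr_\gamma K=\epsilon fN,\qquad
\gamma=g+df^2,\quad N=(1+|df|_g^2)^{-1/2}.
\end{equation}
This is the regularized Jang equation of \cite{SY81}, except for the factor $N$ on
the right-hand side. Constants will be independent of $\epsilon$ and of the member
of the family. A tensor is \emph{uniformly bounded} if it and each of its
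$\gamma$-covariant derivatives are bounded by such constants.

\begin{prop}\label{prop:umbilic}
There is a $c>0$ such that, for all sufficiently small $\epsilon$, the family is
homotopic in $\cD(\Mb)$ to a family $(g_*,h_*g_*)$ with $\mu-|J|\ge c$ and
\[
g_*=w^4\gamma,\qquad h_*=\tfrac14w^2\epsilon f.
\]
Here $f$ solves \eqref{eq:jang}, $w>0$, and $w$ and $1/w$ are uniformly bounded.
\end{prop}

The homotopy is built from $\R$-invariant data $(\mathbf g,\mathbf K)$ on
$\Mb\times\R$, whose densities $\boldsymbol\mu$ and $\mathbf J$ are again defined by
\eqref{eq:constraints}. We first recall how Kaluza--Klein reduction returns such
data to $\Mb$. Let $\sigma$ be a coordinate on $\R$, and write
\[
\mathbf g=g+u^2(d\sigma+\mathcal A)^2,\qquad
\mathbf K=K+\varepsilon\otimes\mathbf n+\mathbf n\otimes\varepsilon
+\lambda\,\mathbf n\otimes\mathbf n,\qquad \mathbf n=u(d\sigma+\mathcal A),
\]
where $g,K,u,\mathcal A,\varepsilon,\lambda$ are tensors on $\Mb$. The
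\emph{reduction} of $(\mathbf g,\mathbf K)$ is $u^{1/4}\cdot(g,K+\frac12\lambda g)$.
In particular, the reduction of a product $(g+dz^2,K)$ is $(g,K)$.

\begin{lem}\label{lem:KK}
The densities of the reduction satisfy
$u(\tilde\mu-|\tilde J|_{\tilde g})\ge\boldsymbol\mu-|\mathbf J|$.
\end{lem}
\begin{proof}
Let $F=d\mathcal A$, and let $(\mu,J)$ be the densities of $(g,K)$. The formulas for
a Riemannian submersion give
\begin{align*}
\boldsymbol\mu&=\mu-u^{-1}\Delta u+\lambda\tr K-\tfrac18u^2F_{ij}F^{ij}-|\varepsilon|^2,\\
\mathbf J^{\rm hor}&=J+K(\nabla\log u,\cdot)-\lambda\,d\log u-d\lambda+uF(\varepsilon,\cdot).
\end{align*}
Comparing with \eqref{eq:conformal}, we find
\begin{align*}
u\tilde\mu&=\boldsymbol\mu+\tfrac34\left(\lambda^2+|d\log u|^2\right)
+\left(\tfrac18u^2F_{ij}F^{ij}+|\varepsilon|^2\right),\\
u^{1/2}\tilde J&=\mathbf J^{\rm hor}+\tfrac32\lambda\,d\log u-uF(\varepsilon,\cdot).
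\end{align*}
Since $|F(\varepsilon,\cdot)|^2\le\frac12F_{ij}F^{ij}|\varepsilon|^2$, each extra term
in the first line dominates the corresponding term in the second.
\end{proof}

Next consider a foliation by hypersurfaces, in any dimension, with induced metric
$\gamma$, unit normal $\nu$ and lapse $N$. Let $A=\frac1{2N}\mathcal L_{N\nu}\gamma$
and $H=\tr A$. Split $\mathbf K$ into its tangential part $K^\top$, with trace $P$,
the tangential one-form $\zeta=\mathbf K(\nu,\cdot)$, and $\kappa=\mathbf K(\nu,\nu)$.
With all operators taken on the leaves, the standard decomposition is
\begin{equation}\label{eq:split}
\begin{aligned}
\boldsymbol\mu&=\tfrac12R-N^{-1}\Delta N-\nu H-\tfrac12(H^2+|A|^2)
+\tfrac12(P^2-|K^\top|^2)+\kappa P-|\zeta|^2,\\
\mathbf J(\nu)&=\di\zeta+2\langle\zeta,d\log N\rangle+\kappa H-\langle A,K^\top\rangle-\nu P,\\
\mathbf J^\top&=N^{-1}\left(\di(NK^\top)-d(N\kappa)+\mathcal L_{N\nu}\zeta\right)-dP+H\zeta.
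\end{aligned}
\end{equation}
Set $q=\zeta-d\log N$, $\theta=H+P$, and
\[
E(q)=\tfrac12R+\di q-|q|^2.
\]
The first two lines of \eqref{eq:split} add up to the identity
\begin{equation}\label{eq:SY}
\boldsymbol\mu+\mathbf J(\nu)=E(q)-\nu\theta-\tfrac12|A+K^\top|^2
+\tfrac12\theta(\theta-2H)+\kappa\theta,
\end{equation}
which is familiar from \cite{SY81} and \cite{AMS08}.

We apply this to the product data $(g+dz^2,K)$, foliated by the level sets of
$\sigma=f-z$. In the coordinates $(x,\sigma)$,
\begin{equation}\label{eq:ADM}
\mathbf g=\gamma(dx-V d\sigma,\,dx-V d\sigma)+N^2d\sigma^2,\qquad N\nu=\partial_\sigma+V,
\end{equation}
with $\gamma$ and $N$ as in \eqref{eq:jang} and $V=\nabla^\gamma f$. Here $|V|\le1$
and $H=\di_g(N\nabla f)$, so equation \eqref{eq:jang} reads $\theta=\epsilon fN$.

\begin{lem}\label{lem:jang}
Equation \eqref{eq:jang} has a unique solution, which depends continuously on the
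data. Moreover:
\begin{enumerate}
\item Every sequence of vertical translates of the graphs of these solutions has a
subsequence that converges smoothly on compact sets, with multiplicity one, to a
properly embedded two-sided hypersurface of $\Mb\times\R$, which may be empty.
\item The metrics $\gamma$ have uniformly bounded geometry, and the sets
$\{|f-z_0|\le1\}$ have bounded $\gamma$-volume. The tensors $\epsilon f$, $df$, $A$,
$K^\top$, $\zeta$, $\kappa$, $N$ and $d\log N$ are uniformly bounded.
\end{enumerate}
\end{lem}
\begin{proof}
The maximum principle gives $|\epsilon f|\le\max|\tr K|$, and hence $|H|\le C$. So
$\nu$ is a unit vector field on $\Mb\times\R$ with bounded divergence. By the
divergence theorem, the domain $G$ below the graph satisfies
$\operatorname{Per}(G)\le\operatorname{Per}(G')+C\operatorname{Vol}(G\triangle G')$
for all compactly supported modifications $G'$. This gives the volume bound.

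In ambient dimension at most seven, a sequence of such almost minimizing boundaries
subconverges locally in $C^{1,\alpha}$, with multiplicity one, to an embedded
boundary. See \cite[Appendix A]{Eic09}, where this approach to Jang's equation
originates. On the graph, \eqref{eq:jang} prescribes $H$ as a function of position
and normal, and this function has bounded derivatives of every order within unit
distance of the graph. Schauder estimates now give the first statement, and all of
the second except for the bound on $d\log N$.

Multiplied by $N$, identity \eqref{eq:SY} takes the form
\[
-\Delta N+2\langle\zeta,dN\rangle-\epsilon f\,VN+bN=0
\]
with $b$ uniformly bounded. The Harnack inequality and Schauder estimates show that
$d\log N$ is uniformly bounded.

For fixed $\epsilon$, the graph has bounded volume and hence bounded diameter. Since
$N=1$ at a maximum of $f$, we obtain a lower bound for $N$, and therefore bounds on
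all derivatives of $f$. These estimates do not use the energy condition, so they
hold with $tK$ in place of $K$ for $0\le t\le1$. After division by $N$, the
linearization of \eqref{eq:jang} is elliptic with zeroth order coefficient
$-\epsilon$. The continuity method, starting from $f=0$, gives existence. The
maximum principle gives uniqueness, and the implicit function theorem gives
continuous dependence.
\end{proof}

From now on $\gamma$ is fixed. Invariant data of the form \eqref{eq:ADM} are
determined by the freely chosen tensors
\[
a=N^2>0,\qquad V,\qquad S=NK^\top,\qquad q,\qquad \omega=N\kappa-V\log N
\]
on $\Mb$. Let $B=NA=\frac12\mathcal L_V\gamma$, let $\Pi$ be the trace-free part of
$S+B$, and define $\vartheta=\theta/N$, so that $a\vartheta=\tr S+\di V$. We measure
the densities by
\[
\sP=\boldsymbol\mu+\mathbf J(\nu),\qquad
\sM=a\left(\boldsymbol\mu-\mathbf J(\nu)\right),\qquad \sT=N\mathbf J^\top.
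\]
Then $\boldsymbol\mu>|\mathbf J|$ exactly when $(\sP,\sM,\sT)$ lies in the interior
of the convex cone
\[
\mathcal C=\{\sP\ge0,\ \sM\ge0,\ \sP\sM\ge|\sT|^2\}.
\]
On invariant tensors $N\nu$ acts as $V$. Substituting in \eqref{eq:SY} and in the
last two lines of \eqref{eq:split} gives
\begin{align}
\sP&=E(q)-\frac{|\Pi|^2}{2a}+\tfrac13a\vartheta^2+\vartheta\omega-\di(\vartheta V),\label{eq:P}\\
\sM-a\sP&=-\Delta a-2\di(aq)+2\langle S,B\rangle-2\omega\di V
+V(a\vartheta-2\di V)+aV\vartheta,\label{eq:M}\\
\sT&=\di S-d(\tr S+\omega)+\mathcal L_Vq+(\di V)q+\tfrac12\vartheta\,da.\label{eq:T}
\end{align}
Let $(a_0,V_0,S_0,q_0,\omega_0)$ describe the product data. These tensors are
uniformly bounded by Lemma \ref{lem:jang}, and for them $\vartheta=\epsilon f$. We
will keep $\vartheta=\epsilon f$ throughout the deformation.

\begin{lem}\label{lem:alpha}
The equation
\begin{equation}\label{eq:alpha}
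-\Delta\alpha-\di\left(\alpha(2q_0-\vartheta V_0)\right)+c_0\alpha=1
\end{equation}
has a unique solution. It is positive, and $\alpha$ and $1/\alpha$ are uniformly bounded.
\end{lem}
\begin{proof}
Let $Y=2q_0-\vartheta V_0$. The adjoint operator $-\Delta+Y\cdot\nabla+c_0$ satisfies
the maximum principle. So it is invertible with a positivity preserving inverse, and
by duality the same is true of the operator in \eqref{eq:alpha}. At a minimum of
$\alpha$ we have $1\le(c_0-\di Y)\alpha$, which gives the lower bound.

Let $\psi=\exp(-\eta\sqrt{1+(f-z_0)^2})$. For a small constant $\eta>0$ we have
$(-\Delta+Y\cdot\nabla+c_0)\psi\ge\frac12c_0\psi$. Hence
$\frac12c_0\int\alpha\psi\le\int\psi\le C$, by the volume bound. Since $z_0$ is
arbitrary and $|df|\le1$, the function $\alpha$ is bounded in $L^1$ on unit balls.
Interior estimates finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:umbilic}]
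By Lemma \ref{lem:KK}, it suffices to deform the product data through invariant data
with $\boldsymbol\mu>|\mathbf J|$. We do this in two steps.

\textbf{Step 1.}\quad For $s\ge0$, keep $V=V_0$ and $q=q_0$, and set
\[
a=a_0+s\alpha,\qquad S=S_0+\tfrac13s\alpha\vartheta\gamma,\qquad
\omega=\omega_0-\tfrac16s\alpha\vartheta.
\]
Both $\vartheta$ and $\Pi$ are unchanged. From \eqref{eq:P} and \eqref{eq:T},
\[
\sP_s\ge\sP_0+\tfrac16s\alpha\vartheta^2\ge c_0,\qquad
\sT_s=\sT_0-\tfrac12s\alpha\,d\vartheta.
\]
By \eqref{eq:alpha}, the right-hand side of \eqref{eq:M} changes by
\[
s\left[-\Delta\alpha-2\di(\alpha q_0)+\di(\alpha\vartheta V_0)+\alpha V_0\vartheta\right]
=s\left[1-c_0\alpha+\epsilon\alpha|V_0|^2\right].
\]
Also $a\sP_s-a_0\sP_0\ge sc_0\alpha$. It follows that $\sM_s\ge\sM_0+s$.

Our hypothesis $\mu-|J|\ge c_0$ says that
$(\sP_0-c_0,\sM_0-c_0a_0,\sT_0)\in\mathcal C$. The triple $(\sP_s,\sM_s,\sT_s)$
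exceeds this one by a triple with $\sP\ge c_0$, $\sM>s$ and $|\sT|\le Cs\epsilon$.
So $(\sP_s,\sM_s,\sT_s)$ is interior to $\mathcal C$ as long as
\begin{equation}\label{eq:srange}
C^2s\epsilon^2\le c_0.
\end{equation}

\textbf{Step 2.}\quad Fix $s\ge1$ and suppose $\epsilon\le1/s$. As $t$ decreases from
$1$ to $0$, set
\begin{gather*}
a=ta_0+s\alpha,\qquad V=tV_0,\qquad S=tS_0+\tfrac13s\alpha\vartheta\gamma,\qquad
\omega=t\omega_0-\tfrac16s\alpha\vartheta,\\
q_t=tq_0-\tfrac12(1-t)\,d\log\alpha.
\end{gather*}
Again $\vartheta$ is unchanged. In the following estimates the constants are also
independent of $s$ and $t$.

For a one-form $q$ let $q^*=-q-d\log\alpha$. A direct computation shows
\begin{equation}\label{eq:dual}
\alpha E(q^*)=\alpha E(q)-\Delta\alpha-2\di(\alpha q).
\end{equation}
Since $\sP_0\ge c_0$, equation \eqref{eq:P} gives $E(q_0)\ge c_0-C(|\vartheta|+1/s)$.
Equations \eqref{eq:alpha} and \eqref{eq:dual} then give
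$\alpha E(q_0^*)\ge1-C(|\vartheta|+1/s)$. Both $q_t$ and $q_t^*$ are convex
combinations of $q_0$ and $q_0^*$, and $E$ is concave; this is the symmetrization of
\cite{GS06}. Therefore
\[
E(q_t),\ E(q_t^*)\ge c_1-C(|\vartheta|+1/s)
\]
for a constant $c_1>0$.

Equation \eqref{eq:P} yields
\[
\sP=E(q_t)+\tfrac16s\alpha\vartheta^2+O(|\vartheta|+1/s).
\]
Since $C|\vartheta|\le\frac16s\alpha\vartheta^2+C'/s$, we have $\sP\ge c_1/2$ for large
$s$. In particular $a\sP\ge s\alpha\sP$, and \eqref{eq:M} and \eqref{eq:dual} yield
\[
\sM\ge s\alpha\left[E(q_t^*)+\tfrac16s\alpha\vartheta^2+O(|\vartheta|+1/s)\right]
\ge\tfrac12c_1s\alpha
\]
for large $s$. Finally, $\sT=O(1)-\frac12s\alpha\,d\vartheta=O(1)$. Hence
\[
\boldsymbol\mu-|\mathbf J|\ge\min(\sP,\sM/a)-|\sT|/\sqrt a\ge c_1/4
\]
for large $s$. We fix such an $s$, and then take $\epsilon\le1/s$ so small that
\eqref{eq:srange} holds.

At $t=0$ we have $N^2=s\alpha$, $V=0$, $\zeta=0$, $K^\top=\frac13N\vartheta\gamma$
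and $\kappa=-\frac16N\vartheta$. The reduction is
$(N\gamma,\frac14N^{3/2}\vartheta\gamma)$, which has the stated form with $w^4=N$.
Lemma \ref{lem:KK} gives the lower bound for $\mu-|J|$. Every step depends
continuously on the member of the family.
\end{proof}

\section{The Dominant Energy Condition}\label{sec:dec}

The goal of this section is the following classification.

\begin{thm}\label{thm:dec}
The space $\cD_\Lambda(M)$ has exactly $2^k$ path components $\cD^e$, indexed by
$e\in\{0,1\}^k$, and each of them is weakly contractible.
\end{thm}

We treat $\cD(\Mb)$ first, and add the cosmological constant and the ends at the
close of the section.

Given a collared region $\Omega$ and $\delta\in(0,\frac12)$, let $\cU_\delta(\Omega)$
be the set of umbilic data $(g,hg)\in\cD(\Mb)$ such that
\begin{enumerate}
\item $h\ge0$ on $\Omega$ and $h\le0$ on its complement, and
\item on the part $S^2\times[-\delta,\delta]$ of the collar, $h=0$ and $g$ is the
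unit round cylinder $g_{S^2}+dz^2$.
\end{enumerate}
These sets grow as $\delta$ decreases. For a simplex $\fs$ of $\cX_e$ we set
$\cU_\delta(\fs)=\bigcap_{\Omega\in\fs}\cU_\delta(\Omega)$.

\begin{lem}\label{lem:U}
If the parts $S^2\times[-2\delta,2\delta]$ of the collars of $\fs$ are disjoint, then
$\cU_\delta(\fs)$ is nonempty and weakly contractible.
\end{lem}
\begin{proof}
Cut $\Mb$ along all the boundary spheres. Then $\cU_\delta(\fs)$ is a product, with
one factor for each resulting piece $W$.

Suppose $W$ lies inside some regions of $\fs$ and outside others. Then $h=0$ on $W$.
These regions all have the same type, so Lemma \ref{lem:type} implies that $W$ has
type $0$ and that $\widehat W$ admits positive scalar curvature. Capping off with
torpedo metrics identifies the factor with the space of positive scalar curvature
metrics on $\widehat W$ that equal a fixed torpedo metric on finitely many fixed
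discs. By Chernysh's theorem \cite[Theorem 1.2]{EF21}, this space is weakly equivalent
to the space of all positive scalar curvature metrics on $\widehat W$. The latter is
contractible by \cite{BK19}.

Now suppose $W$ lies inside every region of $\fs$, so that $h\ge0$ on $W$. Consider
a family in this factor. Attach to each boundary sphere a round cylinder, with $h=0$,
whose length grows from $0$ to $10$. We identify the result with $W$ by
diffeomorphisms that are translations on the $\delta$-collar and the identity
outside the $2\delta$-collar. This is a homotopy within the factor.

Let $\beta$ be a function that vanishes within distance $\delta$ of the new boundary,
equals $1$ on the original piece, and satisfies $0\le\beta\le1$ and
$|d\beta|\le1/(2\pi)$. Then
\[
h_T=\tan(\beta\arctan T)\qquad\text{satisfies}\qquad 4|dh_T|\le1+h_T^2.
\]
We have $R=2$ on the cylinders, and $h\ge0$ and $h_T=T$ on the original piece. So
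$(g,h+h_T)$ satisfies \eqref{eq:umbilic} for all $T\ge0$. Once $T$ is large, we can
contract $(g,h)$ linearly on the original piece to $(g_0,0)$, where $g_0$ is any
fixed metric that is standard on the collar. The same construction shows that the
factor is nonempty. Pieces outside every region of $\fs$ are treated by changing the
sign of $h$.
\end{proof}

We now locate necks in the data provided by Proposition \ref{prop:umbilic}. The
deformation of metrics on $S^2$ used below is that of \cite{MS15}.

\begin{lem}\label{lem:neck}
For a given family there is an $L>0$ with the following property. Let $g_*$ and $f$
be as in Proposition \ref{prop:umbilic}, and let $I$ be an open interval of length $L$
on which $|\epsilon z|\le1/L$. Then $g_*$ has positive scalar curvature on
$f^{-1}(I)$, and for some $z_0\in I$ the set $\Omega=\{f\ge z_0\}$ is a region.
Moreover, $g_*$ can be deformed inside a compact subset of $f^{-1}(I)$, keeping the
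scalar curvature positive there, until it is the unit round cylinder on a collar of
$\Omega$ contained in $f^{-1}(I)$.
\end{lem}
\begin{proof}
On $f^{-1}(I)$ we have $h_*=O(1/L)$, so $R_{g_*}\ge c$ there when $L$ is large.
Suppose the remaining claims fail along a sequence $L_j\to\infty$. We may assume that
the data converge. Since $\Mb$ has finite $g$-volume, we can choose intervals
$(z_j-\sqrt{L_j},z_j+\sqrt{L_j})\subset I_j$ whose preimages have $g$-volume tending
to zero.

Translate the graphs by $-z_j$ and pass to a limit using Lemma \ref{lem:jang}. If the
limit is empty, then $\{f\ge z_j\}$ is empty or all of $\Mb$ for large $j$, and there
is nothing to prove. Otherwise, since $dV_g=N\,dV_\gamma$, the vertical component of
the normal vanishes on the limit. So the limit is $\Sigma\times\R$, with $\Sigma$ a
compact orientable surface. For each fixed $\ell$ and large $j$, we can therefore
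identify $\{|f-z_j|\le\ell\}$ with $\Sigma\times[-\ell,\ell]$ in such a way that
$f=z_j+z$ and, along a subsequence, $g_*$ converges smoothly to
\[
g_\infty=w^4(\gamma_\Sigma+dz^2).
\]
Here $w$ and $1/w$ are bounded along with all derivatives, and $R_{g_\infty}\ge c$.
For large $j$, interpolation with a cutoff deforms $g_*$ to $g_\infty$ on any given
compact set while keeping $R>0$. So we reach a contradiction if the components of
$\Sigma$ are spheres and we can make the required deformation for $g_\infty$. We may
assume that $\Sigma$ is connected.

Let $\mathcal L=-8\Delta+R_\Sigma$ on $\Sigma\times\R$. Since $\mathcal Lw\ge c'w$
with $c'>0$, we have $\int\varphi\mathcal L\varphi\ge c'\int\varphi^2$ for compactly
supported $\varphi$. Taking $\varphi$ to vary slowly in $z$ shows that
$-8\Delta_\Sigma+R_\Sigma$ has positive first eigenvalue. Testing with a constant
shows that $\Sigma$ is a sphere.

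Write $\gamma_\Sigma=e^{2v}g_{S^2}$, and set $\gamma_r=e^{2(1-r)v}g_{S^2}$ for
$0\le r\le1$. The quadratic form of $-8\Delta_{\gamma_r}+R_{\gamma_r}$ is affine in
$r$ and positive at both endpoints, so it is positive for all $r$. Let $\psi_r>0$ be
the first eigenfunction, normalized to have mean value $1$. Then
$G_r=\psi_r^4(\gamma_r+dz^2)$ is a smooth path of positive scalar curvature metrics,
and $G_1$ is the unit round cylinder.

For $0\le t\le1$, first replace $w$ by $w+t\chi(z/\ell)(\psi_0-w)$. This deforms
$g_\infty$ to a metric that equals $G_0$ for $|z|\le\ell$. Then replace $G_0$ by
$G_{t\chi(2z/\ell)}$. In both steps the derivatives of the cutoff contribute
$O(1/\ell)$, so the scalar curvature stays positive if $\ell$ is large.
\end{proof}

\begin{prop}\label{prop:normalform}
Let $Q$ be a finite connected simplicial complex, and let $D:Q\to\cD(\Mb)$ be
continuous. There is an $L'>0$ such that the following holds for all small $\epsilon$.
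There exist a map $D'$ homotopic to $D$, a finite open cover $\{O_i\}$ of $Q$,
collared regions $\Omega_i$, and $\delta>0$ such that:
\begin{enumerate}
\item $D'(O_i)\subset\cU_\delta(\Omega_i)$.
\item If $i\ne i'$ and $O_i$ meets $O_{i'}$, then $\partial\Omega_i$ and
$\partial\Omega_{i'}$ are disjoint.
\item If $p\in O_i$ and $f_p$ solves \eqref{eq:jang} for $D(p)$, then
$\{f_p\ge L'\}\subset\Omega_i\subset\{f_p>0\}$.
\item All the $\Omega_i$ have the same type.
\end{enumerate}
\end{prop}
\begin{proof}
Let $m=\dim Q$ and $L'=(m+1)L$, and let $I_j=(jL,(j+1)L)$ for $0\le j\le m$. Apply
Proposition \ref{prop:umbilic}. On $\{|f|\le2L'\}$ we have $h_*,dh_*=O(\epsilon)$
and $R_{g_*}\ge c$. So for small $\epsilon$ we can deform $h_*$ linearly to
$h=(1-\chi(f/L'))h_*$ while preserving \eqref{eq:umbilic}. Now $h=0$ where
$|f|\le L'$, and $hf\ge0$ everywhere.

For each $p\in Q$ and each $j$, Lemma \ref{lem:neck} gives a collared region and a
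deformation of $g_*(p)$ supported in $f_p^{-1}(I_j)$. The same collared region works
for all $p'$ near $p$. Indeed, we can first use a cutoff to deform $g_*(p')$ until it
equals $g_*(p)$ on the support of that deformation and on the collar.

Subdivide $Q$ finely, and cover it by the open stars $\tilde O_i$ of the vertices of
the barycentric subdivision. Let $j(i)$ be the dimension of the simplex whose
barycenter is the center of $\tilde O_i$. Stars with the same value of $j(i)$ are
disjoint. If the subdivision is fine enough, then on each $\tilde O_i$ we have a
single collared region $\Omega_i$ and a continuous family of deformations, parametrized
by $[0,1]$ and supported in $f_p^{-1}(I_{j(i)})$.

Choose functions $t_i:Q\to[0,1]$, supported in $\tilde O_i$, that equal $1$ on open
sets $O_i$ which still cover $Q$. At the parameter $p$, run the $i$-th deformation up
to time $t_i(p)$. The deformations that are active at $p$ have disjoint supports, on
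which $h=0$. This defines $D'$ and proves the first three claims.

Suppose $p\in O_i\cap O_{i'}$. On each piece lying in just one of $\Omega_i$ and
$\Omega_{i'}$, the data $D'(p)$ have $h=0$, positive scalar curvature and round
cylindrical ends. Capping these ends and applying Lemma \ref{lem:type} shows that the
piece has type $0$. The last claim follows because $Q$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec} for compact manifolds]
By Lemmas \ref{lem:complex} and \ref{lem:U}, the sets $\cU_\delta(\Omega)$, with
$\Omega$ of type $e$ and $\delta$ small, all lie in a single path component $\cD^e$ of
$\cD(\Mb)$. Proposition \ref{prop:normalform}, with $Q$ a point, shows that there are
no other components.

\textbf{The components are distinct.}\quad Let $\Omega$ be a thin neighborhood of the
union of the $C_i$ with $e_i=1$. The proof of Lemma \ref{lem:U} provides data
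$D_T^e=(g,h_Tg)\in\cU_\delta(\Omega)$, with $g$ independent of $T$, such that on a
fixed neighborhood of $C_i$ we have $h_T=T$ if $e_i=1$, and $h_T=-T$ if $e_i=0$.

Let $f$ solve \eqref{eq:jang} for $D^e_T$, and let $x\in C_i$ with $e_i=1$. Take a
ball in $\Mb\times\R$ of small fixed radius, centered on $\{x\}\times\R$, and raise it
from below until it touches the graph. At the contact point $H\ge-C$, with $C$
depending only on $g$ and the radius, while $\tr_\gamma K\ge2T$. If $2T\ge C+1$, then
\eqref{eq:jang} gives $\epsilon f\ge1$ at that point. Its height is at most $f(x)$, so
$f\ge1/\epsilon$ on $C_i$. Likewise $f\le-1/\epsilon$ on $C_i$ if $e_i=0$.

Suppose that, for such a $T$, a path joins $D^e_T$ to $D^{e'}_T$. Apply Proposition
\ref{prop:normalform} to it with $\epsilon<1/L'$. By the third claim of that
proposition, the regions at the two endpoints have types $e$ and $e'$. By the fourth,
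$e=e'$.

\textbf{The components are weakly contractible.}\quad Let $m\ge1$, and apply
Proposition \ref{prop:normalform} to a map $S^m\to\cD(\Mb)$. Let $e$ be the common
type. Triangulate $S^m$ so that the closed star of each vertex $v$ lies in some
$O_{i(v)}$. Then $\varphi(v)=\Omega_{i(v)}$ defines a simplicial map to $\cX_e$. By
Lemma \ref{lem:complex}, it extends simplicially over a triangulation of the ball
$B^{m+1}$. Decrease $\delta$ so that Lemma \ref{lem:U} applies to every simplex in the
image.

We extend $D'$ over the barycentric subdivision of the ball, requiring that the simplex
corresponding to a chain $\fs_0\subset\dots\subset\fs_l$ be mapped into
$\cU_\delta(\varphi(\fs_0))$. This requirement holds on $S^m$. If it holds on the faces
of a simplex, then the boundary of that simplex is mapped into
$\cU_\delta(\varphi(\fs_0))$, which is nonempty and weakly contractible. So the
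extension exists by induction on skeleta.

Finally, suppose $\Lambda>0$. For a constant $\phi\le1$, passing to $\phi\cdot D$
multiplies $\mu-|J|$ by $\phi^{-4}$. Hence the inclusion
$\cD_\Lambda(\Mb)\subset\cD(\Mb)$ is a weak homotopy equivalence.
\end{proof}

Adding or removing a small ball does not change the type of a region. So every
component of $\cD(\Mb)$ contains data with a \emph{round neck}, on which $K=0$. We use
this twice below.

\begin{proof}[Proof of Theorem \ref{thm:dec} for manifolds with ends]
For $D\in\cD(M)$ and large $\ell$, set
\begin{gather*}
D^\ell=\chi(\rho/\ell)D+(1-\chi(\rho/\ell))(\mathring g,0),\\
u=(1+\rho^2/\ell^2)^{-1/2},\qquad v=1+(1+\rho^2/\ell^2)^{\tau/2}.
\end{gather*}
We claim that, for a given family and all large $\ell$,
\begin{equation}\label{eq:ends}
\cE_{D^\ell}(u)>0,\qquad
\cE_{(1-t)D+tD^\ell}(v)\ge c\rho^{\tau-2}\quad(0\le t\le1)
\end{equation}
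for some $c>0$. In Euclidean space,
\[
-\Delta(1+r^2)^{\beta/2}=-\beta\left(3+(1+\beta)r^2\right)(1+r^2)^{\beta/2-2}.
\]
For $\phi=u$ or $v$ and $r_0\le\rho\le\ell$, this gives
$\cE_D(\phi)\ge-4\Delta\phi-4|K||d\phi|\ge(c-C\rho^\tau)\ell^{-2}$, which is positive
once $r_0$ is fixed large enough. For $\rho\le r_0$, the functions $u$ and $v$ converge
smoothly to positive constants as $\ell\to\infty$. For $\rho\ge\ell$, the Euclidean
term in $\cE(v)$ is at least $c\ell^{-\tau}\rho^{\tau-2}$, and the remaining terms are
$O(\rho^{\tau-2})$. The same estimate holds for $u$ when $\ell\le\rho\le2\ell$. For
$\rho\ge2\ell$, the data $u\cdot D^\ell$ are a round metric with $K=0$. This proves
\eqref{eq:ends}.

Thus $\cl(D)=u\cdot D^\ell$ extends to an element of $\cD(\Mb)$. Its homotopy class
does not depend on the large number $\ell$. Its metric equals $\ell^4dy^2$ at the
points of $\mathcal P$, and we call data on $\Mb$ with this property
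\emph{normalized}. Any family on $\Mb$ can be normalized without changing the members
that already are. To do so, pull back by the time-one flow of a cutoff of the linear
field $y\mapsto-\frac12\log(\ell^{-4}G)y$, where $G$ is the matrix of the metric at
$y=0$.

Let $\bar D$ be a normalized family in $\cD(\Mb)$. Then $D'=u^{-1}\cdot\bar D$ has
$(g'-\mathring g,K')\in C^\infty_{-1}\times C^\infty_{-2}$. Since $\tau>-1$, we have
$\cE_{D'}(v)\ge c\rho^{\tau-2}$ near infinity. Also $\cE_{D'}(u)>0$ everywhere. By
superadditivity,
\[
\operatorname{op}_b(\bar D):=(bu+v)\cdot D'\in\cD(M)
\]
for all large constants $b$. If $\bar D=\cl(D)$, then $D'=D^\ell$, and this holds for
all $b\ge0$. In that case \eqref{eq:ends} gives homotopies in $\cD(M)$,
\[
D\simeq v\cdot D\simeq v\cdot D^\ell\simeq\operatorname{op}_b(\cl(D)).
\]
Consequently, a map $D:S^m\to\cD(M)$ with $m\ge0$ extends over the ball whenever
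$\cl(D)$ does. So $\cl$ is injective on path components, and every component of
$\cD(M)$ is weakly contractible.

It remains to show that $\cl$ is surjective on components. Each component of
$\cD(\Mb)$ contains data with a round neck, and the neck is conformally flat. After an
isotopy, we obtain normalized data $\bar D$ that are conformal to $(dy^2,0)$ near
$\mathcal P$. Then $\cl(\operatorname{op}_b(\bar D))$, formed with a sufficiently large
new value of $\ell$, equals $\phi\cdot\bar D$ for a smooth positive function $\phi$ on
$\Mb$. By superadditivity, $(1-t+t\phi)\cdot\bar D$ joins it to $\bar D$ in $\cD(\Mb)$.
\end{proof}

\section{Removal of Matter}\label{sec:matter}

In this section we show that any timelike source can be subtracted from the constraint
equations, continuously in families.

\begin{prop}\label{prop:removal}
Let $D_p$, $p\in Q$, be a family of data, let $\mathsf n_p$ be a family of pairs that
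are timelike for $g_p$, and let $t:Q\to[0,\infty)$ be continuous. Suppose $D_p$ is
regular whenever $t(p)=0$. Then there is a family of regular data $D'_p$ such that
\[
\Phi(D'_p)=\Phi(D_p)-t(p)\mathsf n_p,
\]
and such that $D'_p=D_p$ whenever $t(p)=0$. We can make $\sup|g'_p-g_p|$ as small as
we like.
\end{prop}

We construct an approximate solution from high-frequency waves and then correct it.
That such waves act as null dust goes back to \cite{CB69} and \cite{Bur89}, and
high-frequency solutions of the constraints near Euclidean data were constructed in
\cite{Tou23}. Adding the waves one at a time follows Nash \cite{Nas54}. The correction
is a version of the one in \cite{CS06}, and we begin with it.

Fix $\delta\in(\tau,\tau/2)$. We use the weighted Sobolev spaces of \cite{Bar86}, with
exponent $6$, so that $W^{2,6}_\delta$ controls $u$ and $\rho\nabla u$ pointwise by
$\rho^\delta$. For a function $v$ and a one-form $Y$ in $W^{2,6}_\delta$, with $v$ small, set
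\[
D[v,Y]=(1+v)\cdot(g,K+B),\qquad
B_{ij}=\mathring\nabla_iY_j+\mathring\nabla_jY_i-\tfrac12g^{ab}\mathring\nabla_aY_b\,g_{ij}.
\]
With $\phi=1+v$, the densities of $D[v,Y]$ are
\begin{equation}\label{eq:ansatz}
\begin{aligned}
\phi^4\tilde\mu&=\mu+\tr K\tr B-\langle K,B\rangle+\tfrac12\left((\tr B)^2-|B|^2\right)-4\phi^{-1}\Delta\phi,\\
\phi^2\tilde J&=J+\di B-d\tr B+4\phi^{-1}(K+B)(\nabla\phi,\cdot).
\end{aligned}
\end{equation}
The data enter \eqref{eq:ansatz} only through $g$, $\mathring\nabla g$, $K$ and
$\Phi(D)$. The linearization $L_D$ at $(v,Y)=0$ has principal part
$(-4\Delta v,\Delta Y)$, and its lower order coefficients are affine in
$(\mathring\nabla g,K,\Phi(D))$. It is Fredholm from $W^{2,6}_\delta$ to
$L^6_{\delta-2}$ \cite{Bar86}. The annihilator of its range consists of smooth pairs
$Z$ such that $|Z|+\rho|\mathring\nabla Z|\to0$ at infinity.

\begin{lem}\label{lem:submersion}
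Let $D_p$ be a family of regular data. Let $\tilde D_p$ be a family of data that is
sufficiently close to $D_p$, and let $\Theta_p$ be a family in $C^\infty_{\tau-2}$ that
is sufficiently close to $\Phi(D_p)$ in $L^6_{\delta-2}$. Then there is a family of
regular data $D'_p$ with $\Phi(D'_p)=\Theta_p$, and $D'_p=\tilde D_p$ whenever
$\Theta_p=\Phi(\tilde D_p)$. Moreover $\sup|g'_p-g_p|$ tends to zero with the two
distances.
\end{lem}
\begin{proof}
Suppose $Z$ annihilates the range of $L_{D_p}$, and also annihilates $\Phi'(D_p)\xi$
for every smooth compactly supported variation $\xi$. Then $Z$ is a decaying KID, so
it vanishes. Hence $L_{D_p}+\Phi'(D_p)|_\Xi$ is onto for some finite-dimensional space
$\Xi$ of such variations. By compactness one space $\Xi$ works for all $p$, and a
partition of unity gives a continuous family of right inverses $\mathcal R_p$. We solve
\[
\Phi\left((\tilde D_p+\xi)[v,Y]\right)=\Theta_p,\qquad(v,Y,\xi)=\mathcal R_pw,
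\]
for small $w$ by the inverse function theorem.

By \eqref{eq:ansatz}, the pair $(v,Y)$ satisfies a system
$g^{ab}\mathring\nabla_a\mathring\nabla_b(v,Y)=F$, where $F$ involves only first
derivatives of $(v,Y)$. Scaled interior estimates give $(v,Y)\in C^\infty_\delta$.
Since $2\delta<\tau$, it follows that $F\in C^\infty_{\tau-2}$. The Laplacian is
invertible at every weight in $(-1,0)$ when there are ends, so $(v,Y)\in C^\infty_\tau$.
These estimates also give continuity in $p$. The linearization is still onto at the
solution, so the solution is regular.
\end{proof}

\begin{lem}\label{lem:wave}
Let $D$ be data, let $u$ be a coordinate function of a chart, and let $b$ be a smooth
function with compact support in the chart. There are tensors $\mathsf g_1,\mathsf g_2,
\mathsf K_0,\mathsf K_1$ depending on $(x,\theta)$, supported in $\operatorname{supp}b$,
and $2\pi$-periodic in $\theta$ with mean zero, such that
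\[
g^\lambda=g+\lambda^{-1}\mathsf g_1(x,\lambda u)+\lambda^{-2}\mathsf g_2(x,\lambda u),\qquad
K^\lambda=K+\mathsf K_0(x,\lambda u)+\lambda^{-1}\mathsf K_1(x,\lambda u)
\]
satisfy, as $\lambda\to\infty$,
\[
\Phi(g^\lambda,K^\lambda)=\Phi(D)-b^2(|du|_g,du)+O(1/\lambda).
\]
The four tensors are smooth functions of finite jets of $(D,b)$, and $\mathsf g_1$ and
$\mathsf K_0$ depend only on the values of $g$ and $b$. The estimate is uniform in
families and may be differentiated with respect to smooth parameters.
\end{lem}
\begin{proof}
Primes denote $\theta$-derivatives. Use the Gram--Schmidt process to choose a unit,
trace-free, symmetric tensor $\mathsf E$ with $\mathsf E(\nabla u,\cdot)=0$, and set
\[
\mathsf g_1=(8/|du|)^{1/2}\,b\sin\theta\;\mathsf E,\qquad\mathsf K_0=\tfrac12|du|\,\mathsf g_1'.
\]
Define
\[
\Sigma(\mathsf g,\mathsf K)=\left(\tfrac12\mathsf g''(\nabla u,\nabla u)-\tfrac12|du|^2\tr\mathsf g'',\ \
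\mathsf K'(\nabla u,\cdot)-(\tr\mathsf K')\,du\right).
\]
Expanding in $\lambda$ gives
\[
\Phi(g^\lambda,K^\lambda)=\lambda\Sigma(\mathsf g_1,\mathsf K_0)+\Phi(D)
+\Sigma(\mathsf g_2,\mathsf K_1)+F_1+F_2+O(1/\lambda),
\]
where $F_1$ is linear and $F_2$ is quadratic in $(\mathsf g_1,\mathsf K_0)$ and their
derivatives. We have $\Sigma(\mathsf g_1,\mathsf K_0)=0$, and $F_1$ has mean zero.

The term $F_2$ involves no $x$-derivatives. So we can compute it with constant
coefficients, for a plane wave on Euclidean space. Apply \eqref{eq:split} to the planes
on which $u$ is constant. Then $N=1$, $\zeta=0$, $\kappa=0$ and $A=K^\top=\mathsf K_0$.
The functions $H$ and $P$ are periodic and $O(1/\lambda)$, and their normal derivatives
have mean zero. The mean of $|\mathsf K_0|^2$ is $b^2|du|$, so the mean of $F_2$ is
$-b^2(|du|,du)$.

Finally, for a function $\varphi$ and a one-form $Y$,
\[
\Sigma\left(\varphi g,\ Y\otimes du+du\otimes Y-\tfrac12\langle Y,du\rangle g\right)
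=|du|^2(-\varphi'',Y').
\]
So we can choose $\mathsf g_2$ and $\mathsf K_1$ to cancel the part of $F_1+F_2$ with
mean zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:removal}]
Let $\psi=1$ if $M$ is compact, and $\psi=\chi(\rho/\ell)$ otherwise. In the latter
case all data are regular, and $(1-\psi^2)t\mathsf n\to0$ in $L^6_{\delta-2}$ as
$\ell\to\infty$. So we can subtract this part of the source using Lemma
\ref{lem:submersion}, while keeping $\mathsf n_p$ timelike. It remains to subtract the
compactly supported source $\psi^2t\mathsf n$.

A timelike vector is a positive combination of four linearly independent null vectors.
Such a decomposition persists on a neighborhood in $Q\times M$. Using a partition of
unity by squares, we obtain a finite sum
\[
\psi^2t(p)\mathsf n_p=\sum_lb_{l,p}^2\left(|du_l|_{g_p},du_l\right).
\]
Here $u_l$ and $b_{l,p}$ are as in Lemma \ref{lem:wave}, and $b_{l,p}$ is continuous in
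$p$ and contains the factor $\psi\sqrt{t(p)}$. Wherever $\psi t(p)\ne0$, the null
vectors with $b_{l,p}\neq0$ span.

Consider parameters $\xi=(\dot g,\dot K,(\eta_l))$, consisting of smooth compactly
supported tensors and functions. Set
\[
\Phi^\infty_p(\xi)=\Phi(g_p+\dot g,K_p+\dot K)
-\sum_l(1+\eta_l)^2b_{l,p}^2\left(|du_l|_{g_p+\dot g},du_l\right).
\]
Our target is $\Phi_p^\infty(0)$. Let $L_p$ be obtained from $L_{D_p}$ by replacing
$\Phi(D_p)$ with $\Phi_p^\infty(0)$ in its coefficients, and let
\[
\mathcal A_p(v,Y,\xi)=L_p(v,Y)+(\Phi^\infty_p)'(0)\,\xi.
\]
We claim that $\mathcal A_p$ is onto. Suppose $Z$ annihilates its range. Varying the
$\eta_l$ shows that $Z=0$ wherever $\psi t(p)\neq0$. Varying $(\dot g,\dot K)$ then
shows that $Z$ is a KID of $D_p$. If $t(p)>0$, this KID vanishes on an open set, and if
$t(p)=0$, the data $D_p$ are regular. In either case $Z=0$. As before, we can restrict
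$\xi$ to a finite-dimensional space $\Xi$ and choose a continuous family of right
inverses $\mathcal R_p$.

For small $\xi\in\Xi$, start from $(g_p+\dot g,K_p+\dot K)$ and apply Lemma
\ref{lem:wave} once for each $l$, with amplitude $(1+\eta_l)b_{l,p}$. Choose each
frequency, independently of $p$ and $\xi$, after the preceding ones. Letting the
frequencies grow, we obtain a sequence of families $D^j_{p,\xi}$. They equal $D_p$
outside a fixed compact set, and they have the following properties, uniformly in $p$.
\begin{enumerate}
\item $g^j\to g_p+\dot g$ and $\Phi(D^j)\to\Phi_p^\infty(\xi)$ uniformly, along with two
$\xi$-derivatives.
\item $\mathring\nabla g^j$ and $K^j$ are bounded, along with two $\xi$-derivatives. At
$\xi=0$ they converge weakly to $\mathring\nabla g_p$ and $K_p$.
\end{enumerate}
The bound in the second item holds because $\mathsf g_1$ and $\mathsf K_0$ involve no
derivatives of the preceding metric.

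By \eqref{eq:ansatz}, the maps
\[
G^j_p(v,Y,\xi)=\Phi\left(D^j_{p,\xi}[v,Y]\right)\in L^6_{\delta-2}
\]
have uniformly bounded second derivatives near the origin, and
$G^j_p(0)\to\Phi^\infty_p(0)$. Their linearizations at the origin are
$\mathcal A_p+\mathcal B^j_p+o(1)$ in operator norm. Here $\mathcal B^j_p$ is a first
order operator on $(v,Y)$ whose coefficients are bounded, are supported in a fixed
compact set, and converge weakly to zero.

Let $T_j=\mathcal B^j_p\mathcal R_p$. We claim that $\|T_j^2\|\to0$ uniformly in $p$.
Indeed, take a bounded sequence $w_j$ and a convergent sequence of parameters. A
subsequence of $\mathcal R w_j$ converges in $C^1_{\rm loc}$, so $T_jw_j\to0$ weakly.
Then $\mathcal RT_jw_j\to0$ in $C^1_{\rm loc}$, so $T_j^2w_j\to0$ in norm. This proves
the claim. It follows that $I+T_j$ has the uniformly bounded inverse
$(I-T_j)(I-T_j^2)^{-1}$ for large $j$.

The inverse function theorem therefore applies to $G^j_p\circ\mathcal R_p$ on a ball
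whose radius is independent of $j$ and $p$. For large $j$ it gives a unique small
solution of $G_p^j(\mathcal R_pw)=\Phi_p^\infty(0)$, which is continuous in $p$ and tends
to zero as $j\to\infty$. When $t(p)=0$, we have $D^j_{p,0}=D_p$ and $w=0$. Smoothness,
decay and regularity follow as in Lemma \ref{lem:submersion}.
\end{proof}

\section{Classification of Vacuum Data}\label{sec:vacuum}

We can now prove our main result.

\begin{thm}\label{thm:vacuum}
Let $\Mb$ be a compact, connected, oriented three-manifold with $k$ aspherical prime
summands. Let $M=\Mb$ and $\Lambda\ge0$, or let $M$ be the complement of a nonempty
finite set in $\Mb$ and $\Lambda=0$. Then $\cV_\Lambda(M)$ has exactly $2^k$ path
components $\cV^e$, indexed by $e\in\{0,1\}^k$, and each of them is weakly contractible.
Time reversal $K\mapsto-K$ carries $\cV^e$ to $\cV^{(1,\dots,1)-e}$.
\end{thm}
\begin{proof}
Call a path $D_t$, $t\ge0$, an \emph{exit} from $D_0\in\cV_\Lambda(M)$ if, for $t>0$, it
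lies in $\cD_\Lambda(M)$ and satisfies $|J|\le\kappa(\mu-\Lambda)$ for a fixed
$\kappa<1$. By Lemma \ref{lem:submersion}, every family in $\cV_\Lambda(M)$ has a
continuous family of exits, defined for $t\in[0,t_0]$, with
\begin{equation}\label{eq:exit}
\Psi(D_t)=t(\rho^{\tau-2},0).
\end{equation}

Any two exits $D_t$ and $\bar D_t$ from the same point enter the same component of
$\cD_\Lambda(M)$. To see this, fix a small $t$. Apply Lemma \ref{lem:submersion} to the
segment from $D_t$ to $\bar D_t$, with $\Theta$ the segment from $\Phi(D_t)$ to
$\Phi(\bar D_t)$. All the metrics that occur are uniformly close to $g_0$, so the
resulting path lies in $\cD_\Lambda(M)$. Exits therefore define a map
\[
\iota:\pi_0(\cV_\Lambda(M))\to\pi_0(\cD_\Lambda(M)).
\]

Let $m\ge0$, and consider a map $S^m\to\cV_\Lambda(M)$ on which $\iota$ is constant. This
is automatic if $m\ge1$. Follow the exits \eqref{eq:exit} along a collar of $S^m$ in the
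ball $B^{m+1}$, and use Theorem \ref{thm:dec} to fill in the rest of the ball inside
$\cD_\Lambda(M)$. We obtain a family with $\Psi(D_p)=t(p)\mathsf n_p$, where $\mathsf n_p$
is a family of timelike pairs and $t$ vanishes exactly on $S^m$. Proposition
\ref{prop:removal} turns it into a map $B^{m+1}\to\cV_\Lambda(M)$ with the same boundary
values. Hence $\iota$ is injective, and every component of $\cV_\Lambda(M)$ is weakly
contractible.

For surjectivity, we first show that each component of $\cD_\Lambda(M)$ contains regular
data. Only the compact case needs an argument. Take data with a round neck. After a small
conformal perturbation inside the neck, $R$ has a nondegenerate critical point there at
which its Hessian has distinct eigenvalues. Since $K=0$ near this point, the KID equations
say that $Z_1$ is a Killing field and that
$\nabla^2Z_0-(\Delta Z_0)g-Z_0\operatorname{Ric}=0$. The divergence of the last equation
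is $Z_0\,dR=0$, so $Z_0$ vanishes near the point. The field $Z_1$ preserves $R$. It
therefore vanishes at the critical point, where its skew-symmetric derivative commutes
with the Hessian and so vanishes as well. Thus $Z=0$. A constant rescaling places these
data in $\cD_\Lambda(\Mb)$.

Now let $D\in\cD_\Lambda(M)$ be regular. Apply Proposition \ref{prop:removal} with
$Q=[0,1]$, $D_p=D$, $\mathsf n_p=\Psi(D)$ and $t(p)=p$. We obtain a path that starts at
$D$, satisfies $\Psi(D'_p)=(1-p)\Psi(D)$, and has metrics uniformly close to $g$. Its
reverse is an exit from $D'_1\in\cV_\Lambda(M)$. So $\iota$ is a bijection, and we set
$\cV^e=\iota^{-1}(\cD^e)$.

Finally, time reversal commutes with $\cl$ and preserves exits. It carries
$\cU_\delta(\Omega)$ to the corresponding set for the complementary region. This proves
the last claim.
\end{proof}

We say that the summand $M_i$ is \emph{expanding} for data in $\cV^e$ if $e_i=1$, and
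\emph{collapsing} if $e_i=0$. The terminology reflects the models $D^e_T$, for which
$K=\pm Tg$ on $C_i$. Since $k=0$ exactly when $\Mb$ admits positive scalar curvature, we
obtain the following counterpart of the Yamabe classification in \cite{DM15}.

\begin{cor}
The following are equivalent:
\begin{enumerate}
\item $\Mb$ carries a Yamabe positive metric.
\item $\cV_\Lambda(M)$ is path connected.
\item $\cV_\Lambda(M)$ is weakly contractible.
\item Some element of $\cV_\Lambda(M)$ can be deformed through $\cV_\Lambda(M)$ to its
time reverse.
\end{enumerate}
\end{cor}

Our last result concerns the spacetimes that these data generate.

\begin{cor}
Let $M$ be compact, and let $D\in\cV^e$. Then every smooth spacelike Cauchy surface of the
maximal development of $D$ carries data in $\cV^e$, where we identify Cauchy surfaces
along a timelike flow. If $e$ is neither $(0,\dots,0)$ nor $(1,\dots,1)$, then the mean
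curvature of every such surface changes sign. In particular, the development has no CMC
Cauchy surface.
\end{cor}
\begin{proof}
The development has no Killing fields, so the data on every Cauchy surface are regular
\cite{Mon75}. Each smooth spacelike Cauchy surface is the zero set of a Cauchy temporal
function \cite{BS06}, and convex combinations of such functions are again Cauchy temporal
functions. So any two of these surfaces are joined by a path of them. This proves the
first claim.

Suppose $(g,K)\in\cV_\Lambda(M)$ has $\tr K\ge0$. The data $(g,K+tg)$ have
$\mu=\Lambda+2t\tr K+3t^2$ and $J=0$, so they form an exit. For large $T$, the segment
from $(g,K+Tg)$ to $(g,Tg)$ lies in $\cD_\Lambda(M)$, and
$(g,Tg)\in\cU_\delta(\Mb)$. Hence $(g,K)\in\cV^{(1,\dots,1)}$. The case $\tr K\le0$
follows by time reversal.
\end{proof}

Thus, whenever $k\ge2$, spacetimes without CMC slices fill at least $2^k-2$ entire
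components of the space of vacuum data. None of them can be deformed, through regular
vacuum data, to a spacetime that has such a slice.

\end{document}
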